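\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aff}{\operatorname{Aff}}

\title{Isometry groups and zeros of Killing fields\\
of compact pseudo-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-equicontinuous flows preserving a smooth connection and a
volume on a compact manifold. We show that each component of the fixed set
of such a flow carries a parallel geodesic foliation of positive dimension.
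For a pseudo-Riemannian metric of any signature, this means that the fixed
set is lightlike. We deduce that a non-zero Euler characteristic forces the
identity component of the isometry group to be compact for metrics of
signature $(2,q)$, and that the same holds for the automorphism groups of
almost pseudo-Hermitian structures of every signature. Nothing is assumed
about analyticity, completeness or the fundamental group. For general
metrics of index at least four, we reduce the problem to a foliated form of
Chern's conjecture, which we leave open.
\end{abstract}

\section{Killing dynamics}

Which compact manifolds carry a pseudo-Riemannian metric with a non-compact
isometry group? In Lorentz signature much is known. D'Ambra \cite{DA}
excluded simply connected analytic manifolds. Adams--Stuck \cite{AS} and
Zeghib \cite{Z2} listed the connected groups that occur. In \cite{Z1},
Zeghib attached to any divergent sequence of isometries, after extraction,
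a lightlike geodesic foliation of codimension one.

Higher signature is much less understood; see the survey \cite{Me}. Simple
connectivity is no longer an obstruction, as an example of index two in
\cite{DA} shows. Gromov's theory \cite{Gr,DG} describes the isometry groups
of simply connected {\bf analytic} manifolds. Baues, Globke and Zeghib
\cite{BGZ} proved compactness for simply connected {\bf homogeneous}
manifolds of finite volume and index at most two. We look here for an
obstruction that needs none of these hypotheses.

The natural candidate is the Euler characteristic. It vanishes on every
compact Lorentz manifold, and index two is the first indefinite case where
it can say something. If $\chi(M)\neq0$, every Killing field has zeros. So
we are led to ask what the zeros of a non-equicontinuous Killing field look
like. It turns out that a lightlike geodesic foliation is still present,
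this time on the zero set.

Throughout, $M$ is a compact connected manifold without boundary, all data
are $C^\infty$, and $\nabla$ is a torsion free connection. A vector field
$X$ is {\bf affine} if its flow $f^t$ preserves $\nabla$. It is
{\bf equicontinuous} if this flow is relatively compact in the affine group
$\Aff(M)$. We call $X$ {\bf recurrent} if the recurrent points of $f^t$ are
dense. By the Poincar\'e recurrence theorem, this holds as soon as $X$
preserves a volume (a smooth positive density). In particular it holds for
Killing fields of pseudo-Riemannian metrics. The {\bf index} of a metric of
signature $(p,q)$ is $\min(p,q)$.

We write $A=\nabla X$, that is, $Av=\nabla_vX$. A {\bf nilpotent block} of
$A$ at a point is a Jordan block with eigenvalue $0$ and size at least $2$.

\begin{theorem}\label{theo.zeros}
Let $X$ be a recurrent affine vector field on $M$ which is not
equicontinuous, and let $Z$ be a connected component of its zero set.

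\smallskip\noindent
{\bf The geodesic foliation.} Along $Z$, the space $E=\ker A\cap\im A$ is a
non-zero parallel subbundle of $TZ$. It is tangent to a geodesic foliation
of $Z$. In particular, $X$ has no isolated zero.

\smallskip\noindent
{\bf Characteristic numbers.} If $Z$ is oriented, its Pontryagin numbers
vanish. If $X$ preserves an almost complex structure, then $Z$ is almost
complex and all its Chern numbers vanish; in particular $\chi(Z)=0$.

\smallskip\noindent
{\bf The pseudo-Riemannian case.} Suppose that $X$ is a Killing field of a
metric $g$ with Levi-Civita connection $\nabla$. Then $Z$ is lightlike, and
$E$ is the kernel of the restriction of $g$ to $TZ$. Moreover $\chi(Z)=0$,
except possibly when $A$ has at least four nilpotent blocks along $Z$, all
of even size.
\end{theorem}

Thus a Killing field of a compact pseudo-Riemannian manifold preserves a
Riemannian metric as soon as one component of its zero set is
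non-degenerate.

The proof has a dynamical part and a geometric part. The dynamical part
rests on the remark that, for each polynomial $F$, the field $F(A)X$ is
defined on all of $M$ and commutes with $X$. If $E=0$, one of these fields
contracts a neighborhood of $Z$ onto $Z$. This linearizes $f^t$ on an
{\em invariant} open set, where recurrence can be used. The field plays the
role of the radiant field of flat affine geometry \cite{FGH}, although it is
not affine in general. The geometric part is a vanishing of curvature along
$E$, in the spirit of Bott's theorem on foliations \cite{Bo}.

\section{Results on isometry groups}

\subsection{The Euler characteristic}

\begin{theorem}\label{theo.euler}
Suppose that $\chi(M)\neq0$. Then each of the following structures on $M$
has an automorphism group with compact identity component:
\begin{enumerate}
\item[(i)] a pseudo-Riemannian metric of signature $(2,q)$, for any $q$;
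\item[(ii)] a connection, a volume and an almost complex structure, with no
compatibility assumed between them; in particular, an almost
pseudo-Hermitian structure of any signature;
\item[(iii)] a connection and a volume, if $\dim M=4$;
\item[(iv)] a pseudo-Riemannian metric of any signature, if $\dim M\leq9$.
\end{enumerate}
\end{theorem}

In (iv), the signature $(4,4)$ uses Klingler's theorem \cite{Kl}: a compact
flat affine manifold with a parallel volume form has zero Euler
characteristic. Nothing else in this article depends on that theorem.

\begin{corollary}
The identity component of the isometry group is compact for every smooth
pseudo-Riemannian metric on a compact simply connected $4$-manifold, and
for every smooth metric of signature $(2,2k)$ on $S^2\times S^{2k}$. Every
volume preserving affine flow on $S^4$ is equicontinuous.
\end{corollary}

Indeed, all these manifolds have positive Euler characteristic.

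\subsection{What is not proved}

One would like to show that $\chi(M)\neq0$ makes the whole isometry group
compact, in every signature. We fall short of this in two ways.

First, we only treat the identity component. Theorem~\ref{theo.zeros} has
no direct analogue for a single diffeomorphism (\S\ref{examples}).

Second, in index at least four there is the exceptional case of
Theorem~\ref{theo.zeros}. We shall see in \S\ref{proofs} that it would be
settled by a positive answer to the following foliated form of Chern's
conjecture.

\begin{question}\label{question}
Let $Z$ be a compact oriented manifold with a torsion free connection, and
let $E\subset TZ$ be a non-zero parallel subbundle. Suppose that $E$ has a
parallel filtration whose quotients carry parallel symplectic forms and are
flat along the leaves of $E$. Does the Euler class of $E$ vanish on every
smooth invariant transverse measure?
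\end{question}

The answer is yes when $E$ has rank two (Proposition~\ref{benzecri}). This
is what index two requires.

\subsection{Organization of the article}

In \S\ref{calculations} we describe the zero set and show how to remove a
component of zero Euler characteristic. The dynamical argument is in
\S\ref{recurrence}, and the curvature computation in \S\ref{curvature}.
Foliations by affine surfaces are treated in \S\ref{surfaces}. The two
theorems are proved in \S\ref{proofs}, and \S\ref{examples} contains
examples.

\section{Zeros of affine fields. First calculations}\label{calculations}

In this section $X$ is any affine field. If $X(z)=0$, then
$D_zf^t=e^{tA_z}$, and
\begin{equation}\label{linear}
f^t(\exp_zv)=\exp_z(e^{tA_z}v)
\end{equation}
for all $t$ and all $v$ in the domain of $\exp_z$. So $X$ is the linear
field $v\mapsto A_zv$ in normal coordinates at $z$. As in the Riemannian
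case \cite{K1}, the zero set therefore has finitely many components. Each
of them is a compact geodesic submanifold $Z$, with $TZ=\ker A$.

\begin{fact}\label{parallel}
Let $\nabla'$ be any $f^t$-invariant connection on $TM$, possibly with
torsion. Then $A$ is $\nabla'$-parallel along $Z$.
\end{fact}

\begin{proof}
A path in $Z$ is fixed pointwise by $f^t$. Hence parallel transport along
it commutes with $Df^t=e^{tA}$.
\end{proof}

\begin{fact}\label{proper}
If $\{e^{tA_z}\}$ is bounded for some zero $z$, then $X$ is equicontinuous.
\end{fact}

\begin{proof}
The $f^t$-orbit of a frame at $z$ is then relatively compact. The orbit map
of a frame is a closed embedding of $\Aff(M)$ into the frame bundle
\cite[Theorem I.3.2]{K2}.
\end{proof}

\paragraph{The Jordan filtration.}
By Fact~\ref{parallel}, the conjugacy class of $A$ is constant along $Z$.
For $j\geq1$, set
\[
K_j=\ker A\cap\im A^{j-1}=A^{j-1}(\ker A^j),\qquad Q_j=K_j/K_{j+1}.
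\]
The $K_j$ are subbundles of $TZ$, parallel for every invariant connection,
and
\[
TZ=K_1\supset E=K_2\supset K_3\supset\cdots .
\]
The rank of $Q_j$ is the number of Jordan blocks of size $j$ with
eigenvalue $0$. Thus the rank of $E$ is the number of nilpotent blocks.
Since $\nabla$ is torsion free and $E$ is parallel, $E$ is integrable and
its leaves are geodesic.

\begin{proposition}\label{remove}
If every component of the zero set of $X$ has zero Euler characteristic,
then $\chi(M)=0$.
\end{proposition}

\begin{proof}
Let $Z$ be a component. We first check that the bundle $(TM|Z)/\im A$ is
isomorphic to $TZ$. Filter $TM|Z$ by the subbundles $\ker A^j+\im A$,
$j\geq0$. The first is $\im A$, and for large $j$ we get all of $TM|Z$. The
map $A^{j-1}:\ker A^j\to K_j$ is onto, and the preimage of $K_{j+1}$ is
$\ker A^{j-1}+(\im A\cap\ker A^j)$. Therefore
\[
(\ker A^j+\im A)/(\ker A^{j-1}+\im A)\simeq Q_j .
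\]
So both $(TM|Z)/\im A$ and $TZ$ are isomorphic to $\bigoplus Q_j$.

As $Z$ is connected and $\chi(Z)=0$, the bundle $TZ$ has a nowhere
vanishing section. Hence there is a vector field $S$ on $M$ such that
$S(z)\notin\im A_z$ at every zero $z$ of $X$.

We claim that $X+\varepsilon S$ has no zero for small $\varepsilon>0$.
Otherwise $X(x_k)=-\varepsilon_kS(x_k)$, with $\varepsilon_k\to0$ and $x_k$
converging to a zero $z$ of $X$. In normal coordinates at $z$, all values
of $X$ lie in the fixed subspace $\im A_z$. So $S(x_k)\in\im A_z$ in these
coordinates, and in the limit $S(z)\in\im A_z$. This is a contradiction,
and the Poincar\'e--Hopf theorem finishes the proof.
\end{proof}

\section{Recurrence: existence of the foliation}\label{recurrence}

\begin{proposition}\label{existence}
Let $X$ be a recurrent affine field. If $E=0$ along some component $Z$ of
its zero set, then $X$ is equicontinuous.
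\end{proposition}

Assume in this section that $E=0$ along $Z$. Then $TM|Z=TZ\oplus V$, where
$V=\im A$, and $A$ is invertible on $V$. Formula (\ref{linear}) linearizes
the flow near $Z$. It gives no hold on recurrence, because an orbit may
leave the chart and return by a distant route. The next lemma removes this
difficulty.

\begin{lemma}[linearization on an invariant set]\label{koenigs}
There are an $f^t$-invariant open neighborhood $U$ of $Z$ and a continuous
map $h$ from $U$ to the total space of $V$, such that
\[
h\circ f^t=e^{tA}\circ h\quad(t\in\R),\qquad
\lim_{\varepsilon\to0^+}\varepsilon^{-1}h(\exp\varepsilon v)=v\quad(v\in V).
\]
\end{lemma}

\begin{proof}
The characteristic polynomial of $A|V$ is constant along $Z$ and does not
vanish at $0$. So there is a real polynomial $F$ with $F(A)A=1$ on $V$.
Along $Z$, the operator $P=F(A)A$ is the projection onto $V$ with kernel
$TZ$. Consider the vector field on $M$
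\[
Y=-F(A)X .
\]
Both $X$ and $A$ are $f^t$-invariant. Hence the flow $\psi^s$ of $Y$
commutes with $f^t$. The field $Y$ vanishes on $Z$, and its linear part at
each point of $Z$ is $-P$.

Choose a Euclidean structure and a compatible connection on $V$, and a
Riemannian metric on $Z$. They define a Riemannian metric on the total
space of $V$. By the exponential map of $\nabla$, identify a disc bundle
$V_\rho=\{|v|<\rho\}$ with a neighborhood of $Z$ in $M$. Let $I$ be the
radial vector field of $V$. Then $Y+I$ vanishes to second order along the
zero section. After decreasing $\rho$, we have $|Y+I|\leq C|v|^2$ on
$V_\rho$, with $C\rho\leq1/2$.

Let $v\in V_\rho$ and $v_s=\psi^s(v)$. Then
\[
\frac{d}{ds}|v_s|\leq-|v_s|+C|v_s|^2 .
\]
This gives first $|v_s|\leq e^{-s/2}|v|$, so the forward orbit stays in
$V_\rho$. Inserting this bound in the same inequality gives
$|v_s|\leq e^{1-s}|v|$.

Consider now the curve $w_s=e^sv_s$ in $V$. Its vertical speed is at most
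$Ce^s|v_s|^2$, and its horizontal speed is at most $C|v_s|^2$. Both are
$O(e^{-s}|v|^2)$. So $w_s$ converges as $s\to+\infty$, uniformly in $v$, to
a point $h(v)$. This point is joined to $v$ by a path of length $O(|v|^2)$.
Apply this to $\varepsilon v$, and multiply the path by $\varepsilon^{-1}$
in the fibers. We get a path of length $O(\varepsilon)$ from $v$ to
$\varepsilon^{-1}h(\varepsilon v)$, which proves the second formula.

Let $U=\bigcup_{s\geq0}\psi^{-s}(V_\rho)$. It is the set of points whose
forward $\psi^s$-orbit converges to a point of $Z$. It is open, and it is
$f^t$-invariant because $f^t$ commutes with $\psi^s$ and fixes $Z$. The
formula
\[
h(x)=\lim_{s\to+\infty}e^s\psi^s(x),
\]
which is that of Koenigs, extends $h$ continuously to $U$. Fix $x\in U$ and
$t\in\R$. For large $s$, (\ref{linear}) gives
$\psi^s(f^tx)=f^t(\psi^sx)=e^{tA}\psi^s(x)$ in $V_\rho$. Multiplying by
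$e^s$ and passing to the limit, we obtain the first formula.
\end{proof}

\paragraph{Proof of Proposition~\ref{existence}.}
Let $V^e\subset V$ be the real part of the sum of the eigenspaces of $A$
for the purely imaginary eigenvalues. Here we mean true eigenspaces, not
generalized ones. It is a parallel subbundle, hence a closed subset of $V$.

A vector $v$ which is recurrent for $e^{tA}$ belongs to $V^e$. Indeed, the
component of $e^{tA}v$ in the generalized eigenspace of $\lambda$ is
$e^{t\lambda}p(t)$, with $p$ a vector polynomial. If $p(0)\neq0$, this
component can return to $p(0)$ along a sequence $t_k\to\infty$ only when
$\operatorname{Re}\lambda=0$ and $p$ is constant.

If $x\in U$ is recurrent for $f^t$, then $h(x)$ is recurrent for $e^{tA}$.
Such points are dense in $U$, so $h(U)\subset V^e$. The second formula of
Lemma~\ref{koenigs} then gives $V=V^e$. Since $A$ vanishes on $TZ$, the
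group $\{e^{tA}\}$ is bounded, and Fact~\ref{proper} applies.\qed

\section{Curvature along the foliation}\label{curvature}

Let $Z$ be a component of the zero set of an affine field, and let
$\nabla'$ be any invariant connection on $TM$. It induces a connection on
each $Q_j$. We denote its curvature by $\Omega_j$; this is a $2$-form on
$Z$ with values in $\operatorname{End}Q_j$.

\begin{proposition}\label{basic}
For all $j\geq1$, $e\in E$ and $w\in TZ$, we have $\Omega_j(e,w)=0$.
\end{proposition}

\begin{proof}
The curvature $R$ of $\nabla'$ at $z\in Z$ is invariant under $e^{tA}$.
Differentiating, we get
\begin{equation}\label{invariance}
[A,R(u,u')]=R(Au,u')+R(u,Au')\qquad(u,u'\in T_zM).
\end{equation}
Write $e=Au$, and set $B=R(u,w)$ and $T=R(e,w)$. Since $Aw=0$,
(\ref{invariance}) gives $[A,B]=T$. Since also $Ae=0$, it gives $[A,T]=0$.
As in Jacobson's lemma, it follows that
\[
[A^j,B]=j\,TA^{j-1}.
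\]
Let $k\in K_j$, and write $k=A^{j-1}y$ with $A^jy=0$. Applying the last
identity to $y$, we find $j\,Tk=A^jBy$. So $Tk\in\im A^j$. Moreover
$ATk=TAk=0$. Thus $TK_j\subset K_{j+1}$, and $T$ induces zero on $Q_j$.
\end{proof}

\begin{corollary}\label{degree}
Every Chern--Weil form $\eta$ built from the $\Omega_j$ satisfies
$\iota_e\eta=0$ for all $e\in E$. In particular, $\eta=0$ if its degree
exceeds $\rk Q_1=\dim Z-\rk E$.
\end{corollary}

\paragraph{The pseudo-Riemannian case.}
Suppose that $X$ is a Killing field of $g$, and take for $\nabla'$ the
Levi-Civita connection. Then $A$ is skew, so $\im A^j=(\ker A^j)^\perp$. In
particular $E=TZ\cap TZ^\perp$. This bundle is totally isotropic, so its
rank is at most the index of $g$.

We recall the classical forms attached to the Jordan blocks of a skew
operator.

\begin{fact}\label{forms}
Each $Q_j$ carries a parallel non-degenerate bilinear form, which is
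symmetric for odd $j$ and symplectic for even $j$.
\end{fact}

\begin{proof}
For $y,y'\in\ker A^j$, put
\[
b_j(A^{j-1}y,A^{j-1}y')=g(A^{j-1}y,y')=(-1)^{j-1}g(y,A^{j-1}y').
\]
The two expressions show that $b_j$ is well defined on $K_j$ and has the
stated symmetry. Its kernel is $K_j\cap(\ker A^j)^\perp=K_{j+1}$. It is
parallel because $g$ and $A$ are parallel along $Z$.
\end{proof}

The Euler class of an orthogonal bundle is a Chern--Weil class, whatever
the signature. This is false for symplectic bundles, as Milnor's flat plane
bundles show \cite{Mi}. For this reason the blocks of even size need
another argument.

\section{Foliations by affine surfaces}\label{surfaces}

Benz\'ecri \cite{Be} proved that a compact flat affine surface has zero
Euler characteristic. We need the version of this theorem for measured
foliations. It is a consequence of Milnor's inequality \cite{Mi} in
foliated form, which is presumably familiar to specialists. We include a
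proof, using Lusztig's twisted signature operator \cite{Lu}.

\begin{proposition}\label{benzecri}
Let $E$ be the tangent bundle of a $2$-dimensional foliation of a compact
manifold $Z$. Suppose that $E$ has a connection which is flat and torsion
free along the leaves, and a parallel area form $\omega$. Let $\mu$ be an
invariant transverse measure for which almost every leaf has trivial
holonomy. Then $\chi(\mu):=\langle e(E),\mu\rangle=0$.
\end{proposition}

We use the following form of Connes' index theorem \cite{Co,MS}. Let $D$ be
a leafwise operator of Dirac type, formally self-adjoint and odd for some
grading. The spaces of $L^2$ solutions of $D$ on the leaves have finite
$\mu$-dimension. The difference between the dimensions of their even and
odd parts is obtained by evaluating on $\mu$ the Atiyah--Singer class of
the symbol.

\begin{proof}
Choose a complex structure $J$ on $E$ such that $\omega(\cdot,J\cdot)$ is a
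Riemannian metric on the leaves. Let $m$ be the finite measure on $Z$
defined by $\mu$ and the leafwise area $dy$, and let $L_x$ be the leaf
through $x$. The invariance of $\mu$ means that
\begin{equation}\label{transport}
\int_Z\int_{L_x}k(x,y)\,dy\,dm(x)=\int_Z\int_{L_x}k(y,x)\,dy\,dm(x)
\end{equation}
for every Borel function $k\geq0$ on pairs of points of the same leaf. We
have $2\pi\chi(\mu)=\int\kappa\,dm$, where $\kappa$ is the Gauss curvature
of the leaves.

\smallskip
{\em Compact leaves.} Their union $C$ is a saturated Borel set. Apply
(\ref{transport}) on $C$ to the positive and negative parts of
$\kappa(x)/\operatorname{area}(L_x)$. We get
\[
\int_C\kappa\,dm=\int_C\frac{2\pi\chi(L_x)}{\operatorname{area}(L_x)}\,dm(x),
\]
which is zero by Benz\'ecri's theorem. So we may restrict $\mu$ to the
complement of $C$. Almost every leaf is now non-compact and of bounded
geometry, hence of infinite area.

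\smallskip
{\em The operator.} The bundle $W=E\otimes\C$ is flat along the leaves. It
has the parallel Hermitian form $H(u,v)=-i\omega(u,\bar v)$, of signature
$(1,1)$. The involution $\sigma=-iJ$ has eigenbundles $W^{1,0}$ and
$W^{0,1}$, and $H(\sigma\cdot,\cdot)$ is positive definite. We use this
last form to define $L^2$ norms.

Let $d$ be the leafwise differential on $W$-valued forms, and let
$\delta=-{*}d{*}$. As $H$ is parallel, the formal adjoint of $d$ is
$d^*=\sigma\delta\sigma$. Put $D=d+d^*$. Let $\tau_0=i^{p(p-1)+1}{*}$ be
the usual involution on $p$-forms; it satisfies $\tau_0d\tau_0=-\delta$.
Then $\tau=\sigma\tau_0$ is an involution with $\tau d\tau=-d^*$. So $D$ is
odd for two gradings: the parity of the degree, and $\tau$.

For the first grading, the symbol of $D$ is that of the Euler operator
twisted by a bundle of rank two. The index is $2\chi(\mu)$. For the second,
it is that of the signature operator twisted by $W^{1,0}-W^{0,1}$. The
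index is, up to sign,
\[
2\,\langle c_1(W^{1,0})-c_1(W^{0,1}),\mu\rangle=4\chi(\mu).
\]

\smallskip
{\em The kernel.} The leaves are complete and $d^2=0$. So the $L^2$ kernel
of $D$ is the sum of the spaces $\mathcal H^p$ of closed and coclosed $L^2$
forms of degree $p=0,1,2$. Let $\beta_p$ be their $\mu$-dimensions.

On each leaf, $\mathcal H^0$ consists of parallel sections, so it has
dimension at most $2$. Let $a(x)$ be the trace at $(x,x)$ of the kernel of
the orthogonal projection onto $\mathcal H^0$. Then $\int_La\leq2$ on every
leaf $L$, and $\beta_0=\int a\,dm$. By (\ref{transport}),
\[
\int_Za(x)\operatorname{area}(L_x)\,dm(x)\leq2\,m(Z).
\]
The areas being infinite, $a=0$ almost everywhere. So $\beta_0=0$. Also
$\beta_2=0$, because $\tau$ exchanges $\mathcal H^0$ and $\mathcal H^2$.

The first index now gives $\beta_1=-2\chi(\mu)$, and the second gives
$4|\chi(\mu)|\leq\beta_1$. Therefore $\chi(\mu)=0$.
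\end{proof}

\section{Proofs of Theorems \ref{theo.zeros} and \ref{theo.euler}}
\label{proofs}

\paragraph{Proof of Theorem~\ref{theo.zeros}.}
The first statement follows from \S\ref{calculations} and
Proposition~\ref{existence}. In particular $\rk Q_1<\dim Z$. By
Corollary~\ref{degree}, every Chern--Weil form of $\bigoplus Q_j$ of degree
$\dim Z$ vanishes. Since $TZ\simeq\bigoplus Q_j$, the Pontryagin numbers of
$Z$ are zero.

Suppose that $X$ preserves an almost complex structure $J$. The connection
$\nabla'=\nabla-\frac12J(\nabla J)$ is invariant, and it makes $J$
parallel. Along $Z$ the operator $A$ commutes with $J$. So $TZ$ and the
$Q_j$ are complex bundles, the connections induced by $\nabla'$ are
complex, and $TZ\simeq\bigoplus Q_j$ as complex bundles. The same argument
shows that the Chern numbers of $Z$ vanish.

Suppose finally that $X$ is a Killing field. We saw in \S\ref{curvature}
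that $E$ is the kernel of $g|TZ$. Put
\[
Q^{\rm odd}=\bigoplus_{j\ \rm odd}Q_j,\qquad
Q^{\rm even}=\bigoplus_{j\ \rm even}Q_j .
\]
By Fact~\ref{forms}, $Q^{\rm odd}$ has a parallel metric, say of signature
$(r,s)$. After passing to a finite cover of $Z$, its structure group is
$SO_0(r,s)$. If $r$ or $s$ is odd, then $TZ$ has an oriented summand of odd
rank, and $\chi(Z)=0$. So assume that both are even.

The Pfaffian of $\mathfrak{so}(r,s)$ is an invariant polynomial. On
$\mathfrak{so}(r)\oplus\mathfrak{so}(s)$ it restricts, up to sign, to the
product of the two Pfaffians. Hence the real Euler class of $Q^{\rm odd}$
is represented by a constant multiple $\eta$ of the Pfaffian of its
curvature. (This is the argument of the Gauss--Bonnet formula of
\cite{Ch}. If $Q^{\rm odd}=0$, we take $\eta=1$.) Thus
\[
\chi(Z)=\pm\int_Ze(Q^{\rm even})\wedge\eta .
\]

If $A$ has a nilpotent block of odd size, then
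$\deg\eta=\rk Q^{\rm odd}>\rk Q_1$. By Corollary~\ref{degree}, $\eta=0$,
and so $\chi(Z)=0$.

Otherwise $Q^{\rm odd}=Q_1=TZ/E$ and $Q^{\rm even}\simeq E$. Since $\nabla$
is torsion free and $E$ is parallel, the connection on $Q_1$ is the Bott
connection along the leaves. So the metric of $Q_1$ is holonomy invariant,
and so is its volume form $\nu$. The points where a local isometry has a
fixed point and a non-trivial germ form a null set. Hence $\nu$-almost
every leaf has trivial holonomy.

The form $\eta$ is closed, it satisfies $\iota_e\eta=0$ for $e\in E$, and
its degree is the codimension of the foliation. So $\eta=\varphi\nu$, where
$\varphi$ is smooth and constant along the leaves. For a large constant
$c$, we can write $\eta=(\varphi+c)\nu-c\nu$, a difference of two smooth
invariant transverse measures $\mu_1$ and $\mu_2$. Therefore
\begin{equation}\label{reduction}
\chi(Z)=\pm\bigl(\langle e(E),\mu_1\rangle-\langle e(E),\mu_2\rangle\bigr).
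\end{equation}

The rank of $E$ is even and positive. If there are fewer than four
nilpotent blocks, it equals two, and then $E=Q_j$ for a single even $j$. By
Proposition~\ref{basic}, the Levi-Civita connection on $E$ is flat along
the leaves. By Fact~\ref{forms}, it has a parallel area form.
Proposition~\ref{benzecri} shows that both terms of (\ref{reduction})
vanish.\qed

\medskip
In the remaining case, Proposition~\ref{basic} and Fact~\ref{forms} show
that $E$ satisfies the hypotheses of Question~\ref{question}. By
(\ref{reduction}), a positive answer would give $\chi(Z)=0$ there too. The
proof below would then apply to metrics of every signature.

\paragraph{Proof of Theorem~\ref{theo.euler}.}
A connection can be replaced by its torsion free part, which is preserved
by the same transformations. So in each case the identity component $G$ is
a closed connected subgroup of some $\Aff(M)$, and it preserves a volume.
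Suppose that $G$ is not compact. By the Cartan--Malcev--Iwasawa theorem, it
has a one-parameter subgroup which is not relatively compact. Its generator
$X$ satisfies the hypotheses of Theorem~\ref{theo.zeros}. In view of
Proposition~\ref{remove}, we reach a contradiction once we know that
$\chi(Z)=0$ for each component $Z$ of the zero set.

(i) The number of nilpotent blocks is $\rk E$, which is at most the index.
So the exceptional case of Theorem~\ref{theo.zeros} does not occur when the
index is at most three.

(ii) This is the second statement of Theorem~\ref{theo.zeros}.

(iii) Here $1\leq\dim Z\leq3$, and only the case of a surface needs an
argument. If some $K_j$ has rank one, then $Z$ has a line field and
$\chi(Z)=0$. Otherwise $TZ=E=Q_j$ for some $j\geq2$. By
Proposition~\ref{basic}, $Z$ is then a flat affine surface, and
Benz\'ecri's theorem applies.

(iv) The dimension of $M$ is even. By the argument for (i), only the
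signature $(4,4)$ is left, with four nilpotent blocks. They all have size
two, so $TZ=E=Q_2$. By Proposition~\ref{basic} and Fact~\ref{forms}, $Z$ is
a compact flat affine manifold with a parallel symplectic form. Klingler's
theorem gives $\chi(Z)=0$.\qed

\section{Examples}\label{examples}

\subsection{Non-equicontinuous fields with zeros}

Let $\Lambda$ be a lattice in $\C$. On the torus
$\R/2\pi\Z\times\C/\Lambda$, with coordinates $(y,\theta)$, consider the
torsion free connection whose geodesics satisfy
\[
\ddot y=0,\qquad\ddot\theta=i\,\dot y\,\dot\theta .
\]
The flow $f^t(y,\theta)=(y,\theta+t(e^{iy}-1))$ preserves these equations
and the Lebesgue measure. Its derivative grows linearly. Its fixed set is
the $2$-torus $y=0$, along which $A$ has one nilpotent block, of size two.

Now take the diagonal flow on the product of two copies of this torus.
Define real $1$-forms $\alpha_j,\beta_j$ by
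$d\theta_j=e^{iy_j}(\alpha_j+i\beta_j)$, for $j=1,2$. The flow preserves
$\alpha_j$ and $dy_j$, and pulls $\beta_j$ back to $\beta_j+t\,dy_j$. So it
preserves the metric
\[
g=2(dy_1\,\beta_2-dy_2\,\beta_1)+\alpha_1^2+\alpha_2^2 ,
\]
of signature $(2,4)$. The zero set is a $4$-torus, and $E$ is a symplectic
bundle of rank two. Thus the situation of \S\ref{surfaces} does occur in
index two.

\subsection{The role of the hypotheses}

\paragraph{Recurrence.}
On the Hopf manifold $(\R^3-\{0\})/(x\sim2x)$, the linear field
$\operatorname{diag}(0,1,-1)$ is affine and not equicontinuous. Its zero
set consists of two circles, along which $E=0$. So recurrence cannot be
dropped from Theorem~\ref{theo.zeros}.

\paragraph{Flows.}
A hyperbolic element of $SL(2,\Z)$ is an isometry of a flat Lorentz
$2$-torus. It generates a non-compact group, and its fixed points are
isolated. So Proposition~\ref{existence} is special to flows, and the group
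of components of $\Isom(M)$ requires a different method.

\paragraph{Connections.}
The conformal group of the Einstein universe $S^2\times S^{2k}$ is locally
isomorphic to $O(3,2k+1)$, although the Euler characteristic is $4$. So
Theorem~\ref{theo.euler}(i) does not extend to conformal structures.

\end{document}
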